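\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gaps}{\ell^p\textup{-gaps}_n}

\begin{document}

\title[Progressions with prescribed gap lengths in the plane]{A Szemer\'edi-type theorem with prescribed gap lengths in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

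\subjclass[2020]{Primary 05D10; Secondary 11B30, 42B20}
\keywords{Euclidean Ramsey theory, arithmetic progression, Gowers norm, nilmanifold}

\begin{abstract}
Let $n\geq3$ and $p\in[1,\infty)\setminus\{1,\ldots,n-1\}$. Durcik and Kova\v{c} showed that, for $d\geq 2^{n+3}(n+p)$, the $\ell^p$-lengths of gaps of $n$-term progressions in a set $A\subseteq[0,1]^d$ cover an interval whose length is bounded below in terms of $|A|$. We prove this for every $d\geq2$, which is the optimal range. In the same range we show that a set of positive upper Banach density contains $n$-term progressions with gaps of every sufficiently large $\ell^p$-length, which solves a problem of these authors. The main step is to control, by Gowers norms, the count of progressions with gaps on an analytic planar arc. This argument gives no explicit constants. For $d\geq 2^{n+3}(n+p)$ we also remove one exponential from the known estimate and bound the optimal length of the interval, from both sides, by negative powers of Szemer\'edi numbers.
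\end{abstract}

\maketitle

\section{Introduction}

Given $n\geq3$ and $0<\delta\leq1/2$, Szemer\'edi's theorem \cite{Sz} provides a least positive integer $N=N(n,\delta)$ such that all subsets of $\{0,\ldots,N-1\}$ of size at least $\delta N$ contain a nonconstant $n$-term arithmetic progression. Strong upper bounds for these numbers are due to Kelley and Meka \cite{KM} for $n=3$, Green and Tao \cite{GT4} for $n=4$, and Leng, Sah, and Sawhney \cite{LSS} for $n\geq5$. A recent preprint \cite{OAI} gives a bound quasipolynomial in $1/\delta$ for every $n$.

We study a Euclidean version in which the length of the gap is prescribed. For a measurable set $A\subseteq\R^d$ put
\[ \gaps(A):=\big\{\|y\|_{\ell^p} : x,x+y,\ldots,x+(n-1)y\in A\text{ for some }x\big\} \]
and let $\overline\delta(A):=\limsup_{R\to\infty}\sup_x R^{-d}|A\cap(x+[0,R]^d)|$ be its upper Banach density. A planar set with $\overline\delta(A)>0$ determines all large distances, by theorems of Furstenberg, Katznelson, and Weiss \cite{FKW}, Falconer and Marstrand \cite{FM}, and Bourgain \cite{B}. Bourgain also showed that the analogous statement for three-term progressions fails in the Euclidean norm. Cook, Magyar, and Pramanik \cite{CMP} proved it for $p\neq1,2$ in high dimensions. For $n$ terms one has to exclude $p=1,\ldots,n-1$, as Durcik, Kova\v{c}, and Rimani\'c \cite{DKR} observed.

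For all other finite $p$ and for $d\geq2^{n+3}(n+p)$, Durcik and Kova\v{c} \cite[Theorem~2]{DK} proved that if $A\subseteq[0,1]^d$ and $|A|\geq\delta$, then $\gaps(A)$ contains an interval of length bounded below in terms of $n,p,d,\delta$. Their argument gives the length $\exp(-N(n,\delta/4)^{C})$ with $C=C(n,p,d)$. They asked in which dimensions such a theorem holds. They also asked \cite[Problem~4]{DK} whether, at least for large $d$, positive upper Banach density forces all large gap lengths. The latter question was known to have a positive answer only for $n=3$; see the recent account in \cite{KS}. Our main result answers both questions.

\begin{theorem}\label{thm:main}
Let $n\geq3$, $p\in[1,\infty)\setminus\{1,\ldots,n-1\}$, and $d\geq2$.
\begin{itemize}
\item[(a)] For every $\delta>0$ there is $c(n,p,\delta)>0$ such that, for every measurable $A\subseteq[0,1]^d$ with $|A|\geq\delta$, the set $\gaps(A)$ contains an interval of length $c(n,p,\delta)$.
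\item[(b)] If $A\subseteq\R^d$ is measurable and $\overline\delta(A)>0$, then $\gaps(A)$ contains all sufficiently large numbers.
\end{itemize}
\end{theorem}

Both parts fail for $d=1$, as the sets $\{x:\operatorname{dist}(x/\epsilon,\Z)<1/8\}$ show. Thus the ranges of $p$ and $d$ are optimal. We deduce Theorem~\ref{thm:main} from a statement about curves. By a \emph{curved arc} we mean a map $\gamma\colon[0,1]\to\R^2$ that is real-analytic near $[0,1]$ and satisfies $\det(\gamma',\gamma'')\neq0$ everywhere.

\begin{theorem}\label{thm:arc}
Let $n\geq3$ and let $\gamma$ be a curved arc such that
\begin{equation}\label{eq:hyp}
\text{no nonzero homogeneous polynomial of degree $1,\ldots,n-1$ is constant on $\gamma$.}
\end{equation}
For every $0<\delta\leq1/2$ there are $c=c(n,\delta)>0$ and $J=J(n,\gamma,\delta)$ with the following property. If $A\subseteq[0,1]^2$ is measurable, $|A|\geq\delta$, and $\lambda_1,\ldots,\lambda_J\in(0,1]$ satisfy $\lambda_{j+1}\leq\lambda_j/2$, then for some $j$
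\[ \int_0^1\int_{\R^2}\prod_{i=0}^{n-1}\one_A\big(x+i\lambda_j\gamma(t)\big)\dd x\dd t\geq c. \]
\end{theorem}

Condition \eqref{eq:hyp} is necessary, by Bourgain's construction. Indeed, suppose that a nonzero homogeneous polynomial $P$ of degree $1\leq k\leq n-1$ equals $a$ on $\gamma$. Curvature forces $a\neq0$. If the set $\{x\in[0,1]^2:\operatorname{dist}(P(x)/\epsilon,\Z)<2^{-k-2}\}$ contains an $n$-term progression with gap on $\lambda\gamma$, then taking $k$-th differences gives $\operatorname{dist}(k!a\lambda^k/\epsilon,\Z)<1/4$. As $\epsilon\to0$ the excluded values of $\lambda$ become dense, while the measure of the set tends to $2^{-k-1}$.

Our proofs of Theorems~\ref{thm:main} and \ref{thm:arc} use compactness and give no explicit value of $c(n,p,\delta)$ or $J$. In the dimensions treated in \cite{DK} we can be much more precise. Let $\mathcal{L}(n,p,d,\delta)$ be the supremum of the lengths for which Theorem~\ref{thm:main}(a) holds in dimension $d$.

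\begin{theorem}\label{thm:quant}
Let $n\geq3$, $p\in[1,\infty)\setminus\{1,\ldots,n-1\}$, and $d\geq2^{n+3}(n+p)$. Then
\[ N(n,\delta/4)^{-10d-15}\lesssim_{n,p,d}\mathcal{L}(n,p,d,\delta)\leq d\,N(n,2^{2d+1}\delta)^{-1/d}. \]
The lower bound holds for $0<\delta\leq1/2$ and the upper bound for $0<\delta\leq2^{-2d-2}$.
\end{theorem}

The lower bound is better by one exponential than the one in \cite{DK}. It is quasipolynomial in $\delta$ whenever $N(n,\delta)$ is, as in \cite{KM,OAI}. The upper bound shows that any further gain beyond constants and exponents would improve Szemer\'edi's theorem itself. Theorem~\ref{thm:quant} is a short consequence of two estimates from \cite{DK}. We have not been able to combine its strength with the range of Theorem~\ref{thm:main}.

\begin{problem}
Is $\mathcal{L}(n,p,2,\delta)\geq N(n,\delta/C)^{-C}$ for some $C=C(n,p)$?
\end{problem}

The proofs in \cite{CMP,DK} show that the count of progressions changes little when the measure on the $\ell^p$-sphere is mollified. For arcs in the plane this can be false. If $p=3/2$, the polynomial $Q(y)=(1-y_1^3-y_2^3)^2-4y_1^3y_2^3$ vanishes on a quarter of the unit circle. For $n\geq7$ one can write $e^{\mathrm{i}MQ(y)}=\prod_if_i(x+iy)$ with unimodular $f_i$ and arbitrarily large $M$. We therefore decompose the set instead of the measure, using local nilsequences. Regularity across many scales was used for such problems by Bourgain \cite{B} and Lyall and Magyar \cite{LM}, and nilsystems by Ziegler \cite{Z}.

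The main difficulty is to show that Gowers uniform functions do not contribute to the count on a curve. The Cauchy--Schwarz inequality carries structure from a scale $r$ to the scale $r^{2/3}$, with a loss, and the number of such steps cannot be bounded in advance. Two ingredients keep the losses from accumulating. One is an estimate for local nilsequences that does not depend on their complexity. The other is a dichotomy, which comes from the $L^p$-improving property of the arc: an extremal counterexample is either structured at a given scale or far from structured.

Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:scheme} reduces Theorems~\ref{thm:main} and \ref{thm:arc} to two propositions. The first is proved in Section~\ref{sec:structured} and the second in Sections~\ref{sec:uniform}--\ref{sec:reset}. Section~\ref{sec:quant} proves Theorem~\ref{thm:quant} and can be read independently.

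\section{Notation}\label{sec:notation}

We write $a\lesssim_Pb$ if $a\leq Cb$ with $C$ depending only on the parameters $P$. We put $e(t):=e^{2\pi\mathrm{i}t}$ and $\T:=\R^2/\Z^2$.

\subsection*{Nonstandard conventions}
Sections~\ref{sec:scheme}--\ref{sec:reset} take place in an ultrapower of the standard universe, as in \cite{GTZ,TZ}. We use transfer, countable saturation, and Loeb measures, and we omit stars. A number is \emph{limited}, or $O(1)$, if its absolute value is at most a standard number, and $a\approx b$ means that $a-b$ is infinitesimal. Arcs, Lie groups, lattices, degrees, and orders of norms are standard. Scales and coefficients of polynomials need not be.

A \emph{function on $\T$} is an internal measurable real function with limited supremum norm. We identify it with its standard part, which belongs to $L^\infty$ of the Loeb measure. Every real element of that space arises in this way. Integrals are internal, and \emph{their values are replaced by their standard parts} unless we say otherwise. The phrase \emph{for many $h$} means for all $h$ in a set of positive Loeb measure. A nonnegative bounded internal integrand has nonzero integral exactly when its standard part is nonzero for many $h$.

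A function is \emph{$r$-smooth} if its Lipschitz constant is $O(1/r)$.

\subsection*{Gowers norms}
Let $h_1,\ldots,h_s$ be independent random variables, let $h_i^0,h_i^1$ be independent copies, and put $h^\omega:=(h_i^{\omega_i})_i$ for $\omega\in\{0,1\}^s$. If $|b_i|\leq1$ and $b_i$ does not depend on $h_i$, then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
\Big|\E\,F(h)\prod_{i=1}^sb_i(h)\Big|^{2^s}\leq\E\prod_{\omega}F(h^\omega).
\end{equation}
For complex $F$ the factors with odd $|\omega|$ are conjugated.

For $h\in(\R^2)^s$ put $\Delta_hf(x):=\prod_\omega f(x+\omega\cdot h)$. Let $\vec\mu=(\mu_1,\ldots,\mu_s)$ be a list of centered, possibly degenerate, Gaussian probability measures on $\R^2$, which we identify with their product. Define
\[ \cD_{\vec\mu}f(x):=\int\prod_{\omega\neq0}f(x+\omega\cdot h)\dd\vec\mu(h),\qquad [f]_{\vec\mu}:=\langle f,\cD_{\vec\mu}f\rangle. \]
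Let $\mathsf{g}_r$ be the Gaussian with covariance $r^2I$. In subscripts we write $r$ for $\mathsf{g}_r$, and $\mu^{\times s}$ for $s$ copies of $\mu$. We call $f$ \emph{$r$-uniform} if $[f]_{r^{\times s}}=0$ for all $s\geq1$. The order of the subscripts is irrelevant, and
\[ [f]_{\vec\nu,\vec\mu}=\int[\Delta_hf]_{\vec\nu}\dd\vec\mu(h),\qquad [f]_\mu=\sum_{\xi\in\Z^2}|\widehat f(\xi)|^2\,\widehat\mu(\xi). \]
We use the following facts throughout.

\begin{itemize}
\item[(G1)] The Gowers--Cauchy--Schwarz inequality holds, since each Gaussian is a convolution square: $|\iint\prod_\omega f_\omega(x+\omega\cdot h)\dd x\dd\vec\mu(h)|^{2^s}\leq\prod_\omega[f_\omega]_{\vec\mu}$.
\item[(G2)] If the covariance of $\mu'$ is at most $C=O(1)$ times that of $\mu$, then $[f]_{\mu,\vec\mu}\neq0$ implies $[f]_{\mu',\vec\mu}\neq0$. This follows from $\widehat{\mu'}\geq\widehat\mu^{\,C}$ and Jensen's inequality. We may therefore ignore standard dilations of Gaussians in statements about nonvanishing.
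\item[(G3)] If $\Delta_hf$ is not $r$-uniform for many $h$ with respect to $\vec\mu$, then $[f]_{\vec\mu,r^{\times s}}\neq0$ for some $s\geq1$. Indeed, by countable additivity a single $s$ serves many $h$.
\item[(G4)] An internal average $F=\int F_\tau\dd\pi(\tau)$ of functions measurable with respect to a $\sigma$-algebra $\mathcal{Y}$ is $\mathcal{Y}$-measurable, because $F-\E(F|\mathcal{Y})$ is orthogonal to each $F_\tau$. If $\mathcal{Y}$ is translation invariant and $g=\E(f|\mathcal{Y})$, it follows that $[g]_{\vec\mu}=\langle f,\cD_{\vec\mu}g\rangle$, so $[g]_{\vec\mu}\leq[f]_{\vec\mu}$ by (G1).
\end{itemize}

\subsection*{Nilmanifolds}
All Lie groups are connected, simply connected, and nilpotent. A nilmanifold is a quotient $G/\Gamma$ by a lattice, with its Haar probability measure. The \emph{coordinates} of a map $g$ into $G$ are those of $\log g$. The map is \emph{polynomial of degree at most $q$}, or \emph{limited}, if its coordinates are. A connected subgroup $H$ is \emph{rational} if $H\cap\Gamma$ is a lattice in $H$. A \emph{horizontal character} is a continuous homomorphism $\eta\colon G\to\R$ with $\eta(\Gamma)\subseteq\Z$. The kernel of a horizontal character is rational, and every proper rational subgroup lies in the kernel of a nonzero one. We refer to \cite{HK} for these and other basic facts.

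\section{Counting forms and the decomposition}\label{sec:scheme}

Fix $n\geq3$ and a curved arc $\gamma$. For functions on $\T$ define
\[ \Lambda_\lambda(f_0,\ldots,f_{n-1}):=\int_0^1\int_\T\prod_{i=0}^{n-1}f_i\big(x+i\lambda\gamma(t)\big)\dd x\dd t. \]
We will compare the two counts
\[ \cN_\lambda(f):=\Lambda_\lambda(f,\ldots,f),\qquad \cM_\lambda(f):=\int_{[0,1]^2}\int_\T\prod_{i=0}^{n-1}f(x+i\lambda y)\dd x\dd y. \]
The second one is bounded below by Szemer\'edi's theorem in the following form \cite[Lemma~8]{DK}. If $0<\lambda\leq1$, $0<\delta\leq1/2$, $A\subseteq[0,1]^d$, and $|A|\geq\delta$, then
\begin{equation}\label{eq:varn}
\lambda^{-d}\int_{[0,\lambda]^d}\int_{\R^d}\prod_{i=0}^{n-1}\one_A(x+iy)\dd x\dd y\gtrsim_d\delta^{d+1}N(n,\delta/4)^{-d-2}.
\end{equation}

Let $0<r\leq1$. The \emph{cells at scale $r$} are the nonempty intersections of $[0,1)^2$ with the squares $r(m+[0,1)^2)$, $m\in\Z^2$. For a cell $Q$, let $f_Q$ be $f\one_Q$ transported to the unit square by the corresponding affine map. A \emph{local nilfunction at scale $r$} is a function that equals $\Phi(g_Q(x)\Gamma)$ on each cell $Q$. Here $\Phi$ is a standard continuous function on a nilmanifold $G/\Gamma$, and $(g_Q)$ is an internal family of polynomial maps $\R^2\to G$ of bounded degree. It has \emph{order at most $s$} if these degrees and the step of $G$ are at most $s$.

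Local nilfunctions of order at most $s$ form an algebra closed under composition with continuous functions. Let $\cZ_r^s$ be the $\sigma$-algebra they generate, together with the null sets. Let $\cZ_r$ be generated by all $\cZ_r^s$, $s\geq1$, and put $\E_rf:=\E(f|\cZ_r)$. We call $f$ \emph{$r$-structured} if $f=\E_rf$.

Taking $G/\Gamma$ to be a torus, we obtain all functions that are constant on cells and all standard continuous functions of $x/r\bmod\Z^2$. Hence $r$-smooth functions are $\cZ_r^s$-measurable, and so are internal sets that meet each cell in a rectangle. It follows that $\cZ_r^s$ and $\cZ_r$ are translation invariant.

The next lemma is a continuous form of the inverse theorem of Green, Tao, and Ziegler \cite{GTZ} and of its converse. The norms $U^s(\R^2)$ are the usual Gowers norms with respect to Lebesgue measure.

\begin{lemma}\label{lem:inverse}
The following are equivalent:
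\begin{itemize}
\item[(i)] $f$ is $r$-uniform;
\item[(ii)] $\E_rf=0$;
\item[(iii)] for every $s\geq2$ we have $\|f_Q\|_{U^s(\R^2)}=0$ for almost every cell $Q$, with respect to the uniform Loeb measure on cells.
\end{itemize}
Moreover, $\E(f|\cZ_r^s)\neq0$ implies $[f]_{r^{\times(s^2+1)}}\neq0$.
\end{lemma}

\begin{proof}
We begin with the last assertion, which gives (i)$\Rightarrow$(ii). Suppose $\langle f,\psi\rangle\neq0$ for a local nilfunction $\psi$ of order at most $s$, and put $k=s^2+1$. The maps $g_Q$ are adapted to the filtration $(G_{\lceil j/s\rceil})_{j\geq0}$, where $G=G_0=G_1\supseteq G_2\supseteq\cdots$ is the lower central series. This filtration has length at most $s^2$. The points $g_Q(x+\omega\cdot h)\Gamma$, $\omega\in\{0,1\}^k$, thus form a Host--Kra cube, and one vertex of such a cube is a fixed continuous function of the others \cite[Chapters~12 and 14]{HK}. If $h$ has law $\mathsf{g}_{\epsilon r}^{\times k}$, then all $x+\omega\cdot h$ lie in one cell outside an event of probability $O(\epsilon)$. The Tietze and Stone--Weierstrass theorems now approximate $\psi(x)$ in mean by a finite sum of products $\prod_{\omega\neq0}\psi_\omega(x+\omega\cdot h)$. Take $\epsilon$ small and standard, and apply (G1) and (G2).

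(iii)$\Rightarrow$(i). Since $[f]_r^2\leq[f]_{r,r}$, we can assume $s\geq2$. Split the factor $f(x)$ in $[f]_{r^{\times s}}$ over the cells. The contribution of $Q$ is $r^2$ times a Gowers inner product on $\R^2$, with $f_Q$ as one entry and with standard Gaussian weights in $h_1,\ldots,h_s$. Up to an arbitrarily small standard error, the other entries can be restricted to a standard ball. Fourier inversion writes the $i$-th weight as an integral of the functions $e(\xi\cdot(x+h_i))e(-\xi\cdot x)$. Modulations preserve $U^s$ norms, so the truncated inner product is $O(\|f_Q\|_{U^s})$.

(ii)$\Rightarrow$(iii). It suffices to prove the following standard statement. For $s\geq2$ and $\delta>0$ there are $c>0$ and finitely many pairs $(G/\Gamma,\Phi)$ such that every $f\colon[0,1)^2\to[-1,1]$ with $\|f\|_{U^s}\geq\delta$ satisfies $\int f(x)\Phi(g(x)\Gamma)\dd x\geq c$ for one of these pairs and a polynomial map $g$ of bounded degree. Indeed, if (iii) fails, then one pair serves many cells, and we extend by zero to the other cells.

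By approximation we can take $f(x)=F(\lfloor Mx\rfloor)$ for a large integer $M$. The integral defining $\|f\|_{U^s}^{2^s}$ is an average of normalized discrete Gowers inner products of translates of $F$. Hence the normalized $U^s$ norm of $F$ is $\gtrsim_s\delta$. We move $F$ to an interval of length $2M^2$ by the Freiman isomorphism $m\mapsto m_1+2Mm_2$. The inverse theorem \cite[Conjecture~1.2 and Theorem~1.3]{GTZ} then says that $F$ has correlation $\gtrsim_{s,\delta}1$ with a nilsequence $\Phi(P(m)\Gamma)$, where $P(m)=a^{m_1+2Mm_2}a_0$ with $a,a_0\in G$. The nilmanifold comes from a finite list depending on $s,\delta$, and $\Phi$ has bounded Lipschitz norm. By the Arzel\`a--Ascoli theorem we can take $\Phi$ real and from a finite list.

To remove the floor function we lift, as in \cite[Appendix~C]{GTZ}. Let $\mathcal{P}$ be the group of polynomial maps $\R^2\to G$ adapted to the lower central series, and let $\mathcal{P}_\Gamma$ be the lattice of those that send $\Z^2$ into $\Gamma$. Form the nilpotent group $\widetilde G=\mathcal{P}\rtimes\R^2$, where $vP'v^{-1}=P'(\cdot+v)$, and its lattice $\widetilde\Gamma=\mathcal{P}_\Gamma\rtimes\Z^2$. For $\chi\in C_c((0,1)^2)$ the formula $\widetilde\Phi(vP'\widetilde\Gamma):=\chi(v)\Phi(P'(0)\Gamma)$, $v\in[0,1)^2$, defines a continuous function, and
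\[ \widetilde\Phi\big((Mx)P\,\widetilde\Gamma\big)=\chi(Mx-\lfloor Mx\rfloor)\,\Phi\big(P(\lfloor Mx\rfloor)\Gamma\big). \]
Any fixed $\chi$ with integral $1$ gives the required correlation.
\end{proof}

By Lemma~\ref{lem:inverse} and (G2), we have $\cZ_R\subseteq\cZ_r$ whenever $r=O(R)$. We will split $\one_A$ as
\begin{equation}\label{eq:split}
\one_A=\psi+(\E_\lambda\one_A-\psi)+(\one_A-\E_\lambda\one_A),
\end{equation}
where $\psi$ is a local nilfunction at a scale much larger than $\lambda$. The middle term is an error that will be small in $L^1$. The other two terms are the subject of the following propositions.

\begin{proposition}\label{prop:structured}
Assume \eqref{eq:hyp}. Let $\lambda_0,\lambda_1,\ldots\in(0,1]$ be indexed by the standard integers $j\geq0$ and satisfy $\lambda_{j+1}/\lambda_j\approx0$. If $\psi$ is a local nilfunction at scale $\lambda_0$, then $\cN_{\lambda_j}(\psi)-\cM_{\lambda_j}(\psi)\to0$ as $j\to\infty$.
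\end{proposition}

\begin{proposition}\label{prop:uniform}
Let $\lambda=1$, or let $\lambda>0$ be infinitesimal. If one of the functions $f_i$ is $\lambda$-uniform, then $\Lambda_\lambda(f_0,\ldots,f_{n-1})=0$.
\end{proposition}

Proposition~\ref{prop:uniform} does not require \eqref{eq:hyp}. In particular, it applies to arcs of the Euclidean circle.

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
If $0\leq\psi\leq1$ and $\int\psi\geq\delta/2$, then $\{\psi\geq\delta/4\}$ has measure at least $\delta/4$. By \eqref{eq:varn} there is a standard $c=c(n,\delta)>0$ such that $\cM_\lambda(\psi)\geq3c$ for all such $\psi$ and all $0<\lambda\leq1$.

Suppose that no $J$ works with this $c$. By transfer there is a counterexample with unlimited $J$. Keeping every $\lfloor\sqrt J\rfloor$-th scale, we get an internal set $A$ with $|A|\geq\delta$ and infinitesimal scales $\lambda_j$, for standard $j$, such that $\lambda_{j+1}/\lambda_j\approx0$ and $\cN_{\lambda_j}(\one_A)\leq c$. Progressions that wrap around $\T$ are negligible here, since the scales are infinitesimal.

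The $\sigma$-algebras $\cZ_{\lambda_j}$ increase, so the martingale $\E_{\lambda_j}\one_A$ converges in $L^1$. Hence there are $j_0$ and a local nilfunction $0\leq\psi\leq1$ at scale $\lambda_{j_0}$ such that
\[ \|\E_{\lambda_j}\one_A-\psi\|_{1}\leq\min\{\delta/2,c/n\}\qquad\text{for all }j\geq j_0. \]
In particular $\int\psi\geq\delta/2$. Now \eqref{eq:split}, Proposition~\ref{prop:uniform}, and Proposition~\ref{prop:structured} give, for large $j$,
\[ \cN_{\lambda_j}(\one_A)=\cN_{\lambda_j}(\E_{\lambda_j}\one_A)\geq\cN_{\lambda_j}(\psi)-c>\cM_{\lambda_j}(\psi)-2c\geq c. \]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $p>1$, the points $(u,(1-u^p)^{1/p})$, $1/4\leq u\leq1/2$, form a curved arc. Suppose that a nonzero homogeneous polynomial of degree $k\geq1$ is constant on it. Then this polynomial is a nonzero multiple of $\|y\|_{\ell^p}^k$ on an open cone. By analytic continuation, $(1+u^p)^{k/p}$ equals a polynomial $P(u)$ for all $u>0$. The expansion $1+(k/p)u^p+o(u^p)$ at $0$ shows that $p$ is an integer. Since $P^p=(1+u^p)^k$ and $1+u^p$ has simple roots, $p$ divides $k$. Thus $k\geq p\geq n$, and \eqref{eq:hyp} holds.

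A set $A\subseteq[0,1]^d$ with $|A|\geq\delta$ has a measurable section of area at least $\delta$ parallel to the first coordinate plane. By Theorem~\ref{thm:arc}, there is $J=J(n,p,\delta)$ such that $\gaps(A)$ contains a term of every sequence $\lambda_1,\ldots,\lambda_J\in(0,1]$ with $\lambda_{j+1}\leq\lambda_j/2$. It therefore contains one of the intervals $[4^{-j},2\cdot4^{-j}]$, $1\leq j\leq J$. This proves (a).

For (b), put $\delta=\overline\delta(A)/2$. If arbitrarily large numbers are missing from $\gaps(A)$, choose $J$ of them with consecutive ratios at least $2$. Take a cube with side longer than all of them in which $A$ has density at least $\delta$. Rescaling this cube contradicts the previous paragraph.
\end{proof}

\section{The structured part: proof of Proposition~\ref{prop:structured}}\label{sec:structured}

We need versions of Leibman's equidistribution criterion \cite{L05} and of the factorization theorem of Green and Tao \cite{GTnil} for analytic maps. Related results on dilated curves are due to Bj\"orklund and Fish \cite{BF} and to Kra, Shah, and Sun \cite{KSS}.

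Let $U=[0,1]^m$. Let $\cA$ be an algebra of internal smooth functions on $U$ that contains all constants and is closed under differentiation. We call $\cA$ \emph{regular} if each nonzero element is a constant multiple of a function that is infinitesimally close, with all derivatives, to a nonzero standard real-analytic function. In a regular algebra, limited functions have limited derivatives.

Polynomials form a regular algebra. Another example, on $[0,1]^3$, is the algebra $\cA_{t_0,\tau}$ of finite linear combinations of the functions
\[ (x,t)\mapsto x^\alpha\phi(t_0+\tau t), \]
where $\phi$ is standard and real-analytic near $[0,1]$. Here either $(t_0,\tau)=(0,1)$, or $t_0\in[0,1]$ and $\tau>0$ is infinitesimal. In the first case regularity follows from equivalence of norms in finite dimensions. In the second case, let $V$ be a standard finite-dimensional space of analytic functions. There is a standard $K$ such that $\sum_{k\leq K}|\phi^{(k)}(t_0)|\gtrsim\|\phi\|_V$ on $V$, because this holds at the standard part of $t_0$. The Taylor polynomial of $t\mapsto\phi(t_0+\tau t)$ of degree $K$ thus has norm $\gtrsim\tau^K\|\phi\|_V$. The remainder and its derivatives are $O(\tau^{K+1}\|\phi\|_V)$. Applying this to the coefficient of each $x^\alpha$ proves regularity.

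\begin{lemma}\label{lem:factor}
Let $G/\Gamma$ be a nilmanifold and let $g\colon U\to G$ have coordinates in $\cA$. Let $\cA_0\subseteq\cA$ be a subring containing the limited constants. Then $g=\varepsilon g'b$, where $b\in\Gamma$, the map $\varepsilon$ has coordinates in $\cA_0$, and $g'$ has coordinates in $\cA$ and values in a rational subgroup $H$. Moreover, $g'(0)=1$, and $\eta\circ g'\notin\cA_0$ for every nonzero horizontal character $\eta$ of $H$.
\end{lemma}

\begin{proof}
Write $g(0)=\varepsilon b$ with $\varepsilon$ limited and $b\in\Gamma$. Start with $g'=\varepsilon^{-1}gb^{-1}$ and $H=G$. Suppose $\theta=\eta\circ g'\in\cA_0$ for some $\eta\neq0$, and choose $W\in\log H$ with $\eta(\exp W)=1$. Replace $\varepsilon$, $g'$, $H$ by $\varepsilon\exp(\theta W)$, $\exp(-\theta W)g'$, $\ker\eta$. The group law is polynomial, so the conditions on the coordinates persist. The dimension of $H$ drops, so the process stops.
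\end{proof}

\begin{lemma}\label{lem:equi}
Let $g\colon U\to G$ have coordinates in a regular algebra. Suppose that $\eta\circ g$ has unlimited oscillation for every nonzero horizontal character $\eta$. Then every standard continuous $\Psi\colon U\times G/\Gamma\to\mathbb{C}$ satisfies
\[ \int_U\Psi(u,g(u)\Gamma)\dd u=\int_U\int_{G/\Gamma}\Psi(u,z)\dd z\dd u. \]
\end{lemma}

\begin{proof}
We induct on $\dim G$, the case of dimension zero being trivial. The left side defines a standard probability measure, which we disintegrate as $\mathrm{d}\mu_u(z)\dd u$. Let $Z$ be the center of $G$. By Fej\'er's theorem we can assume that $\Psi$ transforms under $Z/(Z\cap\Gamma)$ by a character $\chi$. If $\chi$ is trivial on a nontrivial rational subgroup of $Z$, we pass to the quotient by this subgroup and use the induction hypothesis.

There remains the case $\dim Z=1$, $\chi\neq1$, in which the right side is zero. By the previous case, almost every $\mu_u$ agrees with Haar measure on $Z$-invariant functions. The modulus of a $\chi$-equivariant function is $Z$-invariant. So integration of continuous $\chi$-equivariant functions against $\mu_u$ is represented by a $\chi$-equivariant vector $v_u\in L^2(G/\Gamma)$. We must show that $v_u=0$ for almost every $u$.

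The logarithmic derivatives $(\partial_kg)g^{-1}$ have coordinates in the regular algebra. Choose $k$ for which the supremum norm $M$ is largest. By hypothesis $M$ is unlimited. The standard part $Y(u)$ of $M^{-1}(\partial_kg)g^{-1}$ is analytic and not identically zero, hence nonzero almost everywhere. For standard $a$ we have
\[ g(u+ae_k/M)\,g(u)^{-1}\approx\exp(aY(u)). \]
An infinitesimal shift of $u$ does not change the integral. Hence $\mu_u$ and $v_u$ are invariant under $\exp(\R Y(u))$ for almost every $u$.

We finish with Mautner's argument. Suppose that $v$ is fixed by $\exp(\R Y)$, where $Y$ is not central. Choose $W$ with $[Y,W]\neq0$, and let $l\geq1$ be maximal with $Y':=\operatorname{ad}_Y^lW\neq0$. As $T\to\infty$,
\[ w_T:=\exp(a\,l!\,T^{-l}W)\to1,\qquad \exp(TY)w_T\exp(-TY)\to\exp(aY'). \]
These two elements move $v$ by the same distance, so $v$ is fixed by $\exp(\R Y')$. Since $Y'$ lies deeper than $Y$ in the lower central series, repeating the argument leads to a nonzero central element. Thus $v_u$ is fixed by $Z$, and $\chi\neq1$ forces $v_u=0$.
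\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structured}]
Progressions that leave their cell are negligible for $j\geq1$. By dominated convergence over the cells, it suffices to show that for each cell the two counts, divided by $\lambda_0^2$, agree for all large $j$. We rescale so that $\lambda_0=1$. The cell becomes a rectangle $Q\subseteq[0,1]^2$, on which $\psi(x)=\Phi(g_0(x)\Gamma_0)$ for a polynomial map $g_0$ into a group $G_0$.

Put $G=G_0^n$, $\Gamma=\Gamma_0^n$, and $g(x,y)=(g_0(x+iy))_{i=0}^{n-1}$. Let $\cA$ be the algebra of polynomials in $(x,y)$. Let $\cA_0$ consist of those $\theta$ for which $\theta(x,\lambda_jy)$ has limited coefficients for some $j$. Factor $g=\varepsilon g'b$ by Lemma~\ref{lem:factor}. There is a standard polynomial map $\varepsilon_0$ such that, for all large $j$ and limited $x,y$,
\begin{equation}\label{eq:slow}
\varepsilon(x,\lambda_jy)\approx\varepsilon_0(x).
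\end{equation}

For a horizontal character $\eta$ of $H$, let $a_{\eta,k}$ be the largest absolute value of a coefficient in the part of $\eta\circ g'$ that is homogeneous of degree $k$ in $y$. Say that two positive numbers have the same order if their ratio is limited and not infinitesimal. For fixed $k$, characters for which the $a_{\eta,k}$ are nonzero and of distinct orders are linearly independent. So only finitely many orders occur among all $a_{\eta,k}$. Hence, for all large $j$ and simultaneously for all $\eta$, the nonzero numbers among $\lambda_j^ka_{\eta,k}$, $k\geq0$, have distinct orders. Fix such a $j$ for which \eqref{eq:slow} also holds, and write $\lambda=\lambda_j$. For every $\eta\neq0$ we then have
\begin{equation}\label{eq:dominant}
\eta\big(g'(x,\lambda y)\big)=M\big(P(x,y)+o(1)\big).
\end{equation}
Here $P\neq0$ is a standard polynomial, homogeneous of some degree $k$ in $y$, with $P(0,0)=0$. The term $o(1)$ is a polynomial with infinitesimal coefficients. The number $M$ is unlimited because $\eta\circ g'\notin\cA_0$.

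We claim that $k\leq n-1$. The function $e(\eta)$ on $H\Gamma/\Gamma$ extends continuously to $G/\Gamma$. By \eqref{eq:slow} and the Stone--Weierstrass theorem, $e(\eta(g'(x,\lambda y)))$ is uniformly approximable on standard bounded sets by finite sums of products $\prod_ib_i(x+i\lambda y)$ with bounded $b_i$. Substitute
\[ x=x'-\lambda\sum_{i=0}^{n-1}ih_i,\qquad y=\sum_{i=0}^{n-1}h_i, \]
where $x',h_0,\ldots,h_{n-1}$ are independent and uniform in $[0,1]^2$. The exponential correlates with one of the products, and the $i$-th factor of that product does not depend on $h_i$. Since $\lambda\approx0$, \eqref{eq:box} and \eqref{eq:dominant} give
\[ \E\,e\bigg(M\Big(\sum_{\omega\in\{0,1\}^n}(-1)^{|\omega|}P\Big(x',\sum_ih_i^{\omega_i}\Big)+o(1)\Big)\bigg)\neq0. \]
If $k\geq n$, the alternating sum is a nonconstant polynomial, and we contradict Lemma~\ref{lem:equi} for $\R/\Z$. This proves the claim.

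The polynomial $P$ is nonconstant. So is $P(x,\gamma(t))$: this is clear for $k=0$, and follows from \eqref{eq:hyp} for $1\leq k\leq n-1$. Therefore Lemma~\ref{lem:equi} applies on $H\Gamma/\Gamma$ both to $g'(x,\lambda y)$ and to $g'(x,\lambda\gamma(t))$. By \eqref{eq:slow}, both counts equal
\[ \int_Q\int_{H\Gamma/\Gamma}\Phi^{\otimes n}\big(\varepsilon_0(x)z\big)\dd z\dd x.\qedhere \]
\end{proof}

\section{The uniform part: proof of Proposition~\ref{prop:uniform}}\label{sec:uniform}

From now on $\Lambda=\Lambda_1$ and $\mathbf f=(f_0,\ldots,f_{n-1})$. We have $\Lambda(\mathbf f)=\langle f_j,D_j\rangle$, where
\[ D_j(x):=\int_0^1\prod_{i\neq j}f_i\big(x+(i-j)\gamma(t)\big)\dd t. \]
The proof rests on three lemmata, which are established in the next two sections.

\begin{lemma}\label{lem:two}
Let $0<r\leq1$ and $a\neq b$. If $f_a$ is $r$-uniform and $f_i$ is $r$-structured for all $i\neq a,b$, then $\Lambda(\mathbf f)=0$.
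\end{lemma}

\begin{lemma}\label{lem:growth}
If $r$ is infinitesimal and all $f_i$ are $r$-structured, then all $D_j$ are $r^{2/3}$-structured.
\end{lemma}

\begin{lemma}\label{lem:reset}
There is $s_0=s_0(n)$ with the following property. If $\rho$ is infinitesimal, $|f_i|\leq1$ for all $i$, and $f_i$ is $\rho$-structured for $i\neq j$, then
\[ |\Lambda(\mathbf f)|^{2^{s_0}}\leq[f_j]_{(\rho^4)^{\times s_0}}. \]
\end{lemma}

We also use Littman's theorem \cite{Li}: convolution with a smooth measure on a compact planar arc of nonvanishing curvature maps $L^{3/2}$ to $L^3$. By periodization, $\Lambda$ is bounded by a constant times $\|f_a\|_{3/2}\|f_b\|_{3/2}$ when the other entries are bounded. For distinct $a,b,c$, write $|f_af_bf_c|=|f_af_b|^{1/2}|f_bf_c|^{1/2}|f_cf_a|^{1/2}$ in the integrand and apply H\"older's inequality with exponents $3,3,3$. If all $|f_i|\leq2$, we obtain
\begin{equation}\label{eq:improving}
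|\Lambda(\mathbf f)|\lesssim_{n,\gamma}\|f_a\|_{9/4}\|f_b\|_{9/4}\|f_c\|_{9/4}\lesssim\big(\|f_a\|_2\|f_b\|_2\|f_c\|_2\big)^{8/9}.
\end{equation}
The point is that the total exponent $8/3$ exceeds $2$.

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
First let $\lambda=1$. Fix $j$, and call $\mathbf f$ admissible if all $|f_i|\leq1$ and $f_j$ is $1$-uniform. Suppose that $\Lambda$ does not vanish on admissible tuples. For a small standard $\kappa>0$, the functional
\[ \Lambda(\mathbf f)-\kappa\sum_i\|f_i\|_2^2 \]
then has a positive supremum over admissible tuples. Admissibility is a countable conjunction of internal conditions, so by saturation the supremum is attained. Fix a maximizer $\mathbf f$, and note that $f_j\neq0$. For $0<r\leq1$ put
\[ \epsilon(r):=\max_i\|f_i-\E_rf_i\|_2. \]
We will show that $\epsilon(1)=0$. This gives the contradiction $f_j=\E_1f_j=0$.

\emph{Step 1: a dichotomy.} Put $u_i=f_i-\E_rf_i$. Replacing $f_i$ by $\E_rf_i$ preserves admissibility, because $\cZ_1\subseteq\cZ_r$. Maximality therefore gives $\kappa\|u_i\|_2^2\leq\langle u_i,D_i\rangle$. On the right, expand each of the other functions as $\E_rf_l+u_l$. The terms with at most two entries $u_l$, counting $u_i$, vanish by Lemma~\ref{lem:two}. The rest are bounded by \eqref{eq:improving}. Thus $\kappa\,\epsilon(r)^2\lesssim_{n,\gamma}\epsilon(r)^{8/3}$, and there is a standard $\epsilon_0>0$ such that for every $r$
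\begin{equation}\label{eq:gap}
\epsilon(r)=0\quad\text{or}\quad\epsilon(r)\geq\epsilon_0.
\end{equation}

\emph{Step 2: reduction to the functions $D_i$.} Let $\mathcal{B}_i$ be the $\sigma$-algebra generated by $D_i$ and $\cZ_1$. Replacing $f_i$ by $\E(f_i|\mathcal{B}_i)$ preserves admissibility and the value of $\Lambda$. By maximality it cannot decrease $\|f_i\|_2$, so $f_i$ is $\mathcal{B}_i$-measurable. Hence $f_i$ is within $\epsilon_0/2$ in $L^2$ of a standard polynomial in $D_i$ and finitely many $1$-structured functions. Substituting $\E_rD_i$ for $D_i$ in this polynomial gives an $r$-structured function. In view of \eqref{eq:gap}, there is a standard $\epsilon_1>0$, independent of $r$, such that
\begin{equation}\label{eq:dualgap}
\max_i\|D_i-\E_rD_i\|_2\leq\epsilon_1\quad\Longrightarrow\quad\epsilon(r)=0.
\end{equation}

\emph{Step 3: induction on scales.} The statement $\epsilon(r)=0$ is not internal, so we cannot induct on it over an unlimited number of scales. Instead, let $\mathrm{P}(r)$ be the statement that
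\[ |\langle u,D_i\rangle|\leq\big([u]_{r^{\times s_0}}\big)^{2^{-s_0}}+\epsilon_1^2/2 \]
for all $i$ and all functions $|u|\leq1$. No standard parts are taken here, so $\mathrm{P}$ is internal. Testing with the $r$-uniform function $u=(D_i-\E_rD_i)/2$ and using \eqref{eq:dualgap}, we see that $\mathrm{P}(r)$ implies $\epsilon(r)=0$.

Conversely, let $r$ be infinitesimal and $\epsilon(r)=0$. Lemma~\ref{lem:growth} and \eqref{eq:dualgap} give $\epsilon(r^{2/3})=0$. Since $(2/3)^6<1/8$, six such steps give $\epsilon(r^{1/8})=0$. Lemma~\ref{lem:reset} with $\rho=r^{1/8}$ now yields $\mathrm{P}(r^{1/2})$.

By transfer of the density of Lipschitz functions in $L^2$, each $f_i$ is infinitesimally close in $L^2$ to an $r_0$-smooth function, for some infinitesimal $r_0$. So $\epsilon(r_0)=0$. Put $r_k=r_0^{2^{-k}}$ for all internal positive integers $k$. Then $\mathrm{P}(r_1)$ holds. Let $k\geq1$ be least such that $r_k\geq1/2$ or $\mathrm{P}(r_{k+1})$ fails. Then $\mathrm{P}(r_k)$ holds, so $\epsilon(r_k)=0$. By the previous paragraph $r_k$ is not infinitesimal. Hence $\cZ_{r_k}=\cZ_1$ and $\epsilon(1)=0$, which settles the case $\lambda=1$.

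Now let $\lambda$ be infinitesimal and $f_j$ be $\lambda$-uniform. Split $f_j$ over the cells $Q$ at scale $\lambda$. The contribution of $Q$ only involves a square of side $C\lambda$ around $Q$, with a standard $C=C(n,\gamma)$. Dilate this square onto $[0,1)^2$. The contribution becomes $(C\lambda)^2$ times the form $\Lambda$ of the arc $\gamma/C$, with a rescaled copy of $(f_j)_Q$ in position $j$. By Lemma~\ref{lem:inverse}, this entry is $1$-uniform for almost every $Q$. There are $O(\lambda^{-2})$ cells, so the case $\lambda=1$ completes the proof.
\end{proof}

\section{Passing to a larger scale: proofs of Lemmata~\ref{lem:two} and \ref{lem:growth}}\label{sec:growth}

We start with a version of the dual--difference interchange of Peluse and Prendiville \cite{PP}.

\begin{lemma}\label{lem:interchange}
Let $F=\int F_\tau\dd\pi(\tau)$ be an internal average of uniformly bounded functions, and suppose $[F]_{\mu,\vec\mu}\neq0$, where $\vec\mu$ has length $s\geq0$. Then for many $h$, with respect to $\vec\mu*\vec\mu$, we have
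\[ \Big\langle u,\int\Delta_hF_\tau\dd\pi(\tau)\Big\rangle\neq0 \]
for some $u$ that is a product of $2^s$ functions of the form $\mu*v$ with $v$ bounded.
\end{lemma}

\begin{proof}
Put $u_h=\mu*\Delta_hF$, so that $\iint u_h\,\Delta_hF\dd x\dd\vec\mu(h)\neq0$. For $s=0$ this is the claim. Otherwise, expand the factor $F(x+h_1+\cdots+h_s)$ as an average over $\tau$. Each of the other factors of $\Delta_hF(x)$ is independent of some $h_i$. Applying \eqref{eq:box} for fixed $x,\tau$, we get
\[ \E\iint\prod_\omega u_{h^\omega}(x)\,F_\tau\Big(x+\sum_ih_i^{\omega_i}\Big)\dd x\dd\pi(\tau)\neq0. \]
Translate $x$ by $-\sum_ih_i^0$ and condition on $h=h^1-h^0$.
\end{proof}

In particular, if $[D_i]_{r,\vec\mu}\neq0$, then for many $h$ there is an $r$-smooth function $u$ with
\begin{equation}\label{eq:ping}
\Lambda(\Delta_hf_0,\ldots,\Delta_hf_{i-1},u,\Delta_hf_{i+1},\ldots,\Delta_hf_{n-1})\neq0.
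\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
We assume $\Lambda(\mathbf f)\neq0$ and show that $f_a$ is not $r$-uniform. We induct on the number of $i\neq a,b$ for which $f_i$ is not $r$-smooth. Suppose there is such an $i$. Then $D_i$ correlates with the $r$-structured function $f_i$, so it is not $r$-uniform, and \eqref{eq:ping} holds with $\vec\mu=\mathsf{g}_r^{\times s}$ for some $s$. The operation $\Delta_h$ preserves both smoothness and structure. By the induction hypothesis, $\Delta_hf_a$ is not $r$-uniform for many $h$, and (G3) applies.

Suppose now that all $f_i$, $i\neq a,b$, are $r$-smooth. With $c=b-a$ we have
\[ \Lambda(\mathbf f)=\int_0^1\big\langle f_a\,f_b(\cdot+c\gamma(t)),w_t\big\rangle\dd t, \]
where the $w_t$ are uniformly $r$-smooth. For small standard $\epsilon>0$, this stays nonzero when $w_t$ is replaced by $\mathsf{g}_{\epsilon r}*w_t$. Moving the convolution to the other side and using the Cauchy--Schwarz inequality, we obtain
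\[ \int\Big\langle\Delta_hf_a,\int_0^1\Delta_hf_b(\cdot+c\gamma(t))\dd t\Big\rangle\dd\mathsf{g}_{\sqrt2\epsilon r}(h)\neq0. \]
By curvature, $\int_0^1e(c\,\xi\cdot\gamma(t))\dd t\to0$ as $|\xi|\to\infty$. So the frequencies in some standard ball make a nonzero contribution. This gives $[f_a]_{1,\sqrt2\epsilon r}\neq0$, and then $[f_a]_{r,r}\neq0$ by (G2).
\end{proof}

The next lemma is a case of the concatenation theory of Tao and Ziegler \cite{TZ}. We include a proof, following the method of Kravitz, Kuca, and Leng \cite{KKL}. Fix $0<R\leq1$, and let $\nu_t$ be the law of $R\zeta\gamma'(t)$, where $\zeta$ is a normal variable with mean $0$ and variance $1$.

\begin{lemma}\label{lem:concat}
If $k\geq1$ and $[f]_{\nu_t^{\times k}}\neq0$ for many $t\in[0,1]$, then $f$ is not $R$-uniform.
\end{lemma}

\begin{proof}
Write $\cD_t$ for $\cD_{\nu_t^{\times k}}$. The function $\int\cD_tf\dd t$ correlates with $f$, so it is nonzero. Hence $\langle\cD_tf,\cD_{t'}f\rangle\neq0$ for many $(t,t')$. Discarding a null set, we can assume $\det(\gamma'(t),\gamma'(t'))\not\approx0$. Fix such a pair. By (G1) we have $[\cD_tf]_{\nu_{t'}^{\times k}}\neq0$. Lemma~\ref{lem:interchange} shows that for many $h'$ the function $v=\Delta_{h'}f$ satisfies $\langle u,\cD_tv\rangle\neq0$, where $u$ has Lipschitz constant $O(1/R)$ in the direction $\gamma'(t')$.

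In $\langle u,\cD_tv\rangle$ freeze the last difference parameter, and apply (G1) in the other $k-1$. We get
\[ \int\langle\Delta_hu,\nu_t*\Delta_hv\rangle\dd\nu_t^{\times(k-1)}(h)=\int\big[u\,v(\cdot+h_k)\big]_{\nu_t^{\times(k-1)}}\dd\nu_t(h_k)\neq0. \]
For $k=1$ the left side is just $\langle u,\cD_tv\rangle$. The left side stays nonzero when $\Delta_hu$ is convolved with a small standard dilate $\widetilde\nu$ of $\nu_{t'}$. The covariance of $\widetilde\nu*\nu_t$ is $\gtrsim R^2I$. So the Cauchy--Schwarz inequality and (G2) give $[v]_{R,\nu_t^{\times(k-1)}}\neq0$. Integrating in $h'$, we conclude that
\[ [f]_{R,\,\nu_t^{\times(k-1)},\,\nu_{t'}^{\times(k-1)}}\neq0\qquad\text{for many }(t,t'). \]

This proves the lemma for $k=1$. For $k\geq2$ we induct. For many $(t',h_0,h')$, with $h_0$ and $h'$ drawn from $\mathsf{g}_R$ and $\nu_{t'}^{\times(k-1)}$, the function $\Delta_{(h_0,h')}f$ satisfies the hypothesis for $k-1$. As in (G3), there is then $s$ such that $[f]_{R^{\times s},\nu_{t'}^{\times(k-1)}}\neq0$ for many $t'$. Apply the induction hypothesis again, now to $\Delta_hf$ with $h$ drawn from $\mathsf{g}_R^{\times s}$, and use (G3).
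\end{proof}

The induction in the next proof is modeled on the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}.

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Put $R=r^{2/3}$. By approximation we can assume that all $f_i$ are $\cZ_r^s$-measurable for some $s$. Let $\mathcal{T}_m$ be the set of $\cZ_r^s$-measurable tuples with $\Lambda(\mathbf f)\neq0$ in which at most $m$ entries are not $r$-smooth. We claim that for every $m\geq0$
\begin{equation}\label{eq:claim}
\text{no entry of a tuple in $\mathcal{T}_m$ is $R$-uniform.}
\end{equation}
This suffices. Indeed, if $v$ is $R$-uniform, then (G4) shows that $v'=\E(v|\cZ_r^s)$ is $R$-uniform and that $\langle v,D_j\rangle=\langle v',D_j\rangle$. The last expression vanishes by \eqref{eq:claim} with $m=n$. Now take $v=D_j-\E_RD_j$.

Let $m=0$. Replacing $t$ by $t+R\zeta$ does not change $\Lambda$. Since $R^2/r\approx0$ and all entries are $r$-smooth, we can then linearize the arc:
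\[ \Lambda(\mathbf f)=\int_0^1\E\int_\T\prod_if_i\big(x+i\gamma(t)+iR\zeta\gamma'(t)\big)\dd x\dd t. \]
Given $j$, write $\zeta=\sum_{i\neq j}\zeta_i$ with independent identically distributed Gaussians, and translate $x$ by $-\sum_{i\neq j}iR\zeta_i\gamma'(t)$. For $i\neq j$, the $i$-th factor no longer depends on $\zeta_i$. By \eqref{eq:box} and (G2), $[f_j]_{\nu_t^{\times(n-1)}}\neq0$ for many $t$, and Lemma~\ref{lem:concat} applies.

Let $m=1$, with exceptional entry $f_i$. Then $D_i$ is $r$-smooth. So $\Lambda$ stays nonzero when $f_i$ is replaced by $\mathsf{g}_{\epsilon r}*f_i$ with a small standard $\epsilon$. This function is $r$-smooth, and it is $R$-uniform if $f_i$ is. We are back in the case $m=0$.

Let $m\geq2$, and assume \eqref{eq:claim} for $m-1$. Consider the statement
\[ \mathrm{S}(a):\quad\text{for all $\mathbf f\in\mathcal{T}_m$ and all $j$ there is $b$ with $a+b\geq1$ and }[f_j]_{r^{\times a},R^{\times b}}\neq0. \]
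The last assertion of Lemma~\ref{lem:inverse} gives $\mathrm{S}(s^2+1)$, and we need $\mathrm{S}(0)$. Assume $\mathrm{S}(a)$ with $a\geq1$, and take $\mathbf f\in\mathcal{T}_m$ and an index $j$. Choose a set of $m$ indices outside which all entries are $r$-smooth. It contains some $i\neq j$. By (G4), replacing $f_i$ by $D_i$ gives another tuple in $\mathcal{T}_m$, on which $\Lambda$ equals $\|D_i\|_2^2\neq0$. Hence $[D_i]_{r^{\times a},R^{\times b}}\neq0$ for some $b$. So \eqref{eq:ping} holds for many $h$, with $\vec\mu=(\mathsf{g}_r^{\times(a-1)},\mathsf{g}_R^{\times b})$. The tuples in \eqref{eq:ping} belong to $\mathcal{T}_{m-1}$, so $\Delta_hf_j$ is not $R$-uniform for many $h$. By (G3) we obtain $\mathrm{S}(a-1)$, and downward induction on $a$ finishes the proof.
\end{proof}

\section{A bound independent of complexity: proof of Lemma~\ref{lem:reset}}\label{sec:reset}

We will express $D_j$ locally through correlation functions of a nilpotent group, with step and degrees bounded in terms of $n$. The first lemma shows that the dimension of that group does not matter. It is a standard statement, to be used by transfer. Its proof is Bergelson's PET induction \cite{Be}, in the nilpotent form of Leibman \cite{L98}; compare also Frantzikinakis \cite{F}.

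\begin{lemma}\label{lem:pet}
Let $K/\Gamma$ be a nilmanifold of step at most $k$, let $g_1,\ldots,g_m\colon\R^2\to K$ be polynomial of degree at most $q\geq1$, and let $\Phi_0,\ldots,\Phi_m$ be real measurable functions bounded by $1$. Put
\[ C(x):=\int_{K/\Gamma}\Phi_0(z)\prod_{i=1}^m\Phi_i(g_i(x)z)\dd z. \]
If $s$ is large enough in terms of $m,k,q$, then for all independent identically distributed $h_1,\ldots,h_s\in\R^2$ and all Borel $F\colon\R^2\to[-1,1]$,
\[ \big|\E\,(FC)(h_1+\cdots+h_s)\big|^{2^s}\leq\E\prod_\omega F(h_1^{\omega_1}+\cdots+h_s^{\omega_s}). \]
\end{lemma}

\begin{proof}
Let $\mathfrak{k}=\mathfrak{k}_0=\mathfrak{k}_1\supseteq\mathfrak{k}_2\supseteq\cdots$ be the lower central series of $\log K$. For $l\geq0$ let $\cG_l$ consist of the maps $\exp(\sum_\alpha a_\alpha x^\alpha)$ with $a_\alpha\in\mathfrak{k}_{\lceil(|\alpha|+l)/q\rceil}$. Then $\cG_0$ is a group containing every $g_i$, the $\cG_l$ are normal subgroups, and $\cG_{kq+1}$ is trivial. If $g\in\cG_l$ and $g(0)=1$, then the constant $\log g(h)$ and the difference $\log g(\cdot+h)-\log g$ lie in $\log\cG_{l+1}$. Hence
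\begin{equation}\label{eq:shift}
g(h)^{-1}g(\cdot+h)\equiv g\pmod{\cG_{l+1}}.
\end{equation}

Absorbing $g_i(0)$ into $\Phi_i$, we can assume $g_i(0)=1$. Factors with $g_i=1$ are absorbed into $\Phi_0$. The \emph{level} of $g_i$ is the $l$ with $g_i\in\cG_l\setminus\cG_{l+1}$. Let $w_l$ be the number of cosets of $\cG_{l+1}$ represented by the maps of level $l$. We prove the inequality for $s\geq s(m,w)$ by lexicographic induction on $w=(w_0,\ldots,w_{kq})$, for all $m$ at once. Only finitely many $w$ occur for a given $m$. If $w=0$, then $C$ is constant and \eqref{eq:box} applies.

Otherwise, apply the Cauchy--Schwarz inequality in $z,h_2,\ldots,h_s$, doubling $h_1$. This removes $\Phi_0$ and replaces $F$ by $F(\cdot+h_1^0)F(\cdot+h_1^1)$. It replaces the maps by the $2m$ maps $g_i(\cdot+h_1^0)$, $g_i(\cdot+h_1^1)$. By \eqref{eq:shift}, after normalization these have the same vector $w$. Let $g_*$ be one of them of the largest level $l$, and substitute $z\mapsto g_*(x)^{-1}z$ in the new correlation function. Each map $g$ becomes $gg_*^{-1}$. The numbers $w_0,\ldots,w_{l-1}$ are unchanged and $w_l$ drops by one. The induction hypothesis with $s-1$ and Jensen's inequality finish the proof.
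\end{proof}

In the next two lemmata, $c_0,\ldots,c_{n-1}$ are distinct standard integers, $U=[0,1]^3$, and $\cA=\cA_{t_0,\tau}$. We let $\beta=\beta(t)$ be a planar curve with coordinates in $\cA$ that is infinitesimally close, with all derivatives, to $(t,t^2/2)$.

\begin{lemma}\label{lem:wronskian}
Let $I$ be a set of $k\geq2$ indices and let $\theta_i$, $i\in I$, be polynomials on $\R^2$. Suppose that $\Theta(x,t)=\sum_{i\in I}\theta_i(x+c_i\beta(t))$ is limited on $U$. Then in each $\theta_i$ the coefficients of degree at least $m=k(k-1)/2$ are limited.
\end{lemma}

\begin{proof}
Since $\Theta\in\cA$, all its derivatives are limited. Put $T_i=\theta_i(x+c_i\beta(t))$ and $\partial=\beta'(t)\cdot\nabla_x$. Iterating $\partial_tT_i=c_i\partial T_i$ gives
\[ \partial_t^l\Theta=\sum_{i\in I}B_l(c_i)T_i,\qquad 0\leq l\leq k-1, \]
where $B_l(c)$ is a polynomial in $c$ with leading term $c^l\partial^l$. For fixed $t$, its coefficients are differential operators in $x$ with limited constant coefficients, so they commute. The determinant of the system is $\partial^m$ times the Vandermonde determinant of the $c_i$. By Cramer's rule $\partial^mT_i$ is limited on $U$. Thus $(\beta'(t)\cdot\nabla)^m\theta_i$ has limited coefficients for every $t$. Since $\beta'(t)\approx(1,t)$, using $m+1$ distinct standard values of $t$ shows the same for all derivatives of $\theta_i$ of order $m$.
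\end{proof}

\begin{lemma}\label{lem:degree}
Let $G=G_0\times\cdots\times G_{n-1}$ have step at most $k$. Let $H$ be a connected subgroup that projects onto each $G_i$ and intersects each factor $G_i$ trivially. Let $g_i\colon\R^2\to G_i$ be polynomial maps, and suppose that at each point of $U$
\[ g(x,t):=\big(g_i(x+c_i\beta(t))\big)_i \]
is a limited element times an element of $H$. Then $g_i=\varepsilon_i\widetilde g_i$, where $\varepsilon_i$ is polynomial with limited coefficients and $\widetilde g_i$ is polynomial of degree at most $q(k,n)$.
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=0$ being trivial. Denote Lie algebras by the corresponding Gothic letters, and let $\mathfrak{z}_i$ be the center of $\mathfrak{g}_i$. Suppose that all components of $Y\in\mathfrak{h}$ except possibly $Y_i$ are central. Then $[Y,\mathfrak{h}]\subseteq\mathfrak{h}\cap\mathfrak{g}_i=0$. Since $\mathfrak{h}$ projects onto $\mathfrak{g}_i$, the component $Y_i$ is central too. So the hypotheses pass to the quotients by the centers. By induction, after multiplying each $g_i$ on the left by a polynomial map with limited coefficients, we have
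\[ \log g_i=P_i+R_i,\qquad\deg P_i\leq q':=q(k-1,n),\qquad R_i\text{ takes values in }\mathfrak{z}_i. \]

Let $0=\mathfrak{z}^{(0)}\subseteq\cdots\subseteq\mathfrak{z}^{(k)}=\mathfrak{g}$ be the upper central series. Choose a linear projection $\pi\colon\mathfrak{g}\to\mathfrak{g}$ with kernel $\mathfrak{h}$ that preserves each $\mathfrak{z}^{(l)}$. Every $a\in G$ can be written uniquely as $\exp(\pi w)\exp(w-\pi w)$. Indeed, by the Baker--Campbell--Hausdorff formula this equation has the form $w=\log a-B(w)$, where $B$ is a polynomial of degree at most $k$. Changing $w$ by an element of $\mathfrak{z}^{(l)}$ changes $B(w)$ by an element of $\mathfrak{z}^{(l-1)}$. So $k$ iterations give the unique solution. Put $\Pi(a):=\pi w$. This is a standard polynomial in $\log a$ of degree at most $k^k$. It is invariant under right multiplication by $H$, and $\Pi(a\exp Y)=\Pi(a)+\pi Y$ for central $Y$.

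It follows that
\[ \Pi(g(x,t))=\Pi\Big(\big(\exp P_i(x+c_i\beta(t))\big)_i\Big)+\sum_i\pi R_i(x+c_i\beta(t)) \]
is limited and has coordinates in $\cA$. The first term on the right has degree at most $k^kq'$ in $x$. Differentiating in $x$, we find that $\sum_i(\partial^\alpha\pi R_i)(x+c_i\beta(t))$ is limited whenever $|\alpha|=k^kq'+1$. By Lemma~\ref{lem:wronskian}, the coefficients of $\pi R_i$ of degree greater than $q(k,n):=k^kq'+n^2$ are limited. The same holds for $R_i$, because $\pi$ is injective on $\mathfrak{g}_i$. These terms are central, so they can be moved into $\varepsilon_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reset}]
By (G4), replacing $f_j$ by $\E_\rho f_j$ preserves the left side and does not increase the right side. By approximation we can then assume that all $f_i$ are local nilfunctions at scale $\rho$, with the functions $\Phi$ bounded by $1$. Translating $x$ and relabeling, we take $j=0$ and write the configuration as $x+c_i\gamma(t)$, where the $c_i$ are distinct integers and $c_0=0$.

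\emph{Step 1: localization.} Put $\tau=\rho^{3/2}$. For $x_0\in\T$ and $t_0\in[0,1]$, let $L$ be the matrix with columns $\tau\gamma'(t_0)$ and $\tau^2\gamma''(t_0)$. Define
\[ \beta(t):=L^{-1}\big(\gamma(t_0+\tau t)-\gamma(t_0)\big),\qquad F_i(x):=f_i\big(x_0+c_i\gamma(t_0)+Lx\big). \]
By Taylor's formula, $\beta$ is as in the two preceding lemmata. Moreover, $\Lambda(\mathbf f)$ is the average over $(x_0,t_0)$ of
\[ \Lambda':=\int_U\prod_iF_i(x+c_i\beta(t))\dd x\dd t. \]
Let $h_1,\ldots,h_{s_0}$ be independent, with $Lh_i$ distributed as $\mathsf{g}_{\rho^4/\sqrt2}$. They are infinitesimal almost surely, since $\|L^{-1}\|=O(\rho^{-3})$. We will prove that for almost every $(x_0,t_0)$
\begin{equation}\label{eq:local}
|\Lambda'|^{2^{s_0}}\leq\int_{[0,1]^2}\E\prod_\omega F_0\Big(x+\sum_ih_i^{\omega_i}\Big)\dd x.
\end{equation}
The average of the right side is $[f_0]_{(\rho^4)^{\times s_0}}$, so the lemma follows by Jensen's inequality.

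For almost every $(x_0,t_0)$, the points $x_0+c_i\gamma(t_0)$ are at distance at least $\rho^{5/4}$ from the boundaries of cells. Fix such a pair. Then each $F_i$ is given by a single polynomial map for all limited $x$. Apply Lemma~\ref{lem:factor} to this map, with $\cA_0$ the polynomials with limited coefficients. Pass to the subgroup and absorb the limited factor into the function. For limited $x$ we get
\[ F_i(x)\approx\Phi_i\big(x,g_i(x)\Gamma_i\big). \]
Here $\Phi_i$ is standard and continuous on $\R^2\times G_i/\Gamma_i$, $|\Phi_i|\leq1$, and $g_i$ is polynomial. Every nonzero horizontal character of $G_i$ has unlimited oscillation along $g_i$ on $[0,1]^2$.

\emph{Step 2: the joint distribution.} Put $G=\prod_iG_i$, $\Gamma=\prod_i\Gamma_i$, $y_i=x+c_i\beta(t)$, and $g(x,t)=(g_i(y_i))_i$. Factor $g=\varepsilon g'b$ by Lemma~\ref{lem:factor}, with $\cA_0$ the limited elements of $\cA$. Multiplying the $g_i$ on the right by lattice elements, we can assume $b=1$. By Lemma~\ref{lem:equi}, $g'$ is equidistributed in $H\Gamma/\Gamma$.

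We claim that $H$ projects onto $G_i\times G_l$ for all $i\neq l$. Otherwise, a nonzero horizontal character $(\eta_i,\eta_l)$ vanishes on the projection. Then $\eta_i(g_i(y_i))+\eta_l(g_l(y_l))$ is limited. By Lemma~\ref{lem:wronskian} with $k=2$, both $\eta_i\circ g_i$ and $\eta_l\circ g_l$ have limited oscillation, which contradicts Step~1.

Let $K$ be the kernel of the projection $H\to G_0$. It is a normal rational subgroup of $H$, and it projects onto $G_i$ for each $i\geq1$. Averaging a continuous function on $H\Gamma/\Gamma$ over the orbits of $K$ gives a continuous function with the same integral. We apply Lemma~\ref{lem:equi} to the standard part of $(x,t,z)\mapsto\prod_i\Phi_i(y_i,\varepsilon_i(x,t)z_i)$, both before and after this averaging. The result is
\begin{equation}\label{eq:corr}
\Lambda'=\int_UF_0(x)C(x,t)\dd x\dd t,\qquad C(x,t):=\int_{K\Gamma/\Gamma}\prod_{i=1}^{n-1}\Phi_i\big(y_i,g_i(y_i)z_i\big)\dd z.
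\end{equation}

\emph{Step 3: bounding the step and the degrees.} The subgroup $W_i=H\cap G_i$ is rational. It is normal in $G_i$ because $H$ projects onto $G_i$, and it lies in $K$ for $i\geq1$. So $C$ does not change if each $\Phi_i$, $i\geq1$, is averaged over the orbits of $W_i$. We replace all $G_i$ by $G_i/W_i$, and $H$, $K$, $g_i$ by their images. The formula for $C$ remains valid, and now $H\cap G_i$ is trivial for every $i$.

Fix $i$ and take $n-1$ elements of $\mathfrak{g}_i$, indexed by $l\neq i$. By the claim in Step~2, the $l$-th of them lifts to an element of $\mathfrak{h}$ whose $l$-th component is zero. An iterated bracket of all these lifts lies in $\mathfrak{h}\cap\mathfrak{g}_i=0$. Hence each $G_i$, and therefore $K$, has step at most $n-2$. Lemma~\ref{lem:degree} now gives $g_i=\widetilde\varepsilon_i\widetilde g_i$, where $\widetilde\varepsilon_i$ has limited coefficients and $\widetilde g_i$ has degree at most $q(n-2,n)$. For $i\geq1$, a linear right inverse of $\log K\to\mathfrak{g}_i$ lifts $\widetilde g_i$ to a polynomial map into $K$ of the same degree.

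\emph{Step 4: conclusion.} In \eqref{eq:corr} we can replace $x$ by $x+v$, where $v=h_1+\cdots+h_{s_0}$. For infinitesimal $v$, continuity gives
\[ C(x+v,t)\approx\int_{K\Gamma/\Gamma}\prod_{i=1}^{n-1}\Phi_i\big(y_i,\widetilde\varepsilon_i(y_i)\,\widetilde g_i(y_i+v)z_i\big)\dd z. \]
For fixed $(x,t)$, Step~3 shows that the right side is a function of $v$ of the kind treated in Lemma~\ref{lem:pet}. The parameters are $m=n-1$, $k=n-2$, and $q=q(n-2,n)$, and they depend only on $n$. Choose $s_0$ accordingly and apply that lemma with $F=F_0(x+\cdot)$. Integrating over $U$ and using Jensen's inequality, we obtain \eqref{eq:local}.
\end{proof}

\section{Proof of Theorem~\ref{thm:quant}}\label{sec:quant}

All objects in this section are standard, and implicit constants depend on $n,p,d$.

\subsection{The lower bound}
Instead of looking for a whole dyadic interval of good scales, we find one good scale and use continuity. Let $A\subseteq[0,1]^d$ with $|A|\geq\delta$, and put $F(y):=\int\prod_{i=0}^{n-1}\one_A(x+iy)\dd x$, so that $0\leq F\leq1$. Let $\sigma$ be the measure on the unit $\ell^p$-sphere for which
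\[ \int_{\R^d}f=p\int_0^\infty\int f(\lambda y)\dd\sigma(y)\,\lambda^{d-1}\dd\lambda. \]
Let $\varphi$ be the smooth compactly supported bump function fixed in \cite[Section~3]{DK}, and let $\varphi_\epsilon=\epsilon^{-d}\varphi(\cdot/\epsilon)$. The counting quantities of that paper are
\[ \cN^0_\lambda:=\int F(\lambda y)\dd\sigma(y),\qquad\cN^\epsilon_\lambda:=\int F(y)\,\lambda^{-d}(\sigma*\varphi_\epsilon)(y/\lambda)\dd y. \]
Under our assumptions on $n,p,d$, \cite[Proposition~7]{DK} states that $|\cN^0_\lambda-\cN^\epsilon_\lambda|\lesssim\epsilon^{1/3}$ for all $\lambda,\epsilon\in(0,1]$. Differentiating the kernel gives $|\partial_\lambda\cN^\epsilon_\lambda|\lesssim(\epsilon\lambda)^{-1}$. Hence
\begin{equation}\label{eq:holder}
|\cN^0_\lambda-\cN^0_{\lambda'}|\lesssim\epsilon^{1/3}+\frac{\lambda-\lambda'}{\epsilon\lambda}\qquad\text{for }\lambda/2\leq\lambda'\leq\lambda\leq1.
\end{equation}

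Put $N=N(n,\delta/4)$ and $\vartheta=N^{-2d-3}$. A singleton contains no nonconstant progression, so $N>4/\delta$. The cube $[0,1/d]^d$ lies in the unit $\ell^p$-ball, so \eqref{eq:varn} gives $\int_0^1\cN^0_\lambda\dd\lambda\gtrsim\vartheta$. Since $\cN^0_\lambda\lesssim1$, there is $\lambda\in(0,1]$ with $\lambda\gtrsim\vartheta$ and $\cN^0_\lambda\gtrsim\vartheta$. Use \eqref{eq:holder} with $\epsilon=c\vartheta^3$, where $c$ is small. If $c'$ is small in terms of $c$, then $\cN^0_{\lambda'}>0$ for all $\lambda'\in[\lambda-c'\vartheta^5,\lambda]$. This interval lies in $\gaps(A)$, and $\vartheta^5=N^{-10d-15}$.

\subsection{The upper bound}
Put $N=N(n,2^{2d+1}\delta)$. By minimality there is a set $S\subseteq\{0,\ldots,N-2\}$ of density at least $2^{2d+1}\delta$ without nonconstant $n$-term progressions. Let $M=\lfloor(N-1)^{1/d}\rfloor\geq N^{1/d}/4$. Cover $\{0,\ldots,N-2\}$ by at most $2(N-1)/M^d$ intervals of $M^d$ integers. One of them contains at least $4^d\delta M^d$ elements of $S$. Translating and taking digits in base $M$, we get a set $S'\subseteq\{0,\ldots,M-1\}^d$ of at least this size without nonconstant $n$-term progressions. Define
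\[ A:=\bigcup_{m\in S'}M^{-1}\big(m+[0,1/4]^d\big), \]
so that $|A|\geq\delta$. Consider an $n$-term progression in $A$, and let $m_0,\ldots,m_{n-1}\in S'$ be the indices of the cubes containing its terms. The second differences of the $m_i$ are integer vectors in $[-1/2,1/2]^d$, so they vanish. Thus the $m_i$ form a progression in $S'$, and they are all equal. The gap therefore has $\ell^p$-length at most $d/(4M)\leq dN^{-1/d}$. \qed

\begin{thebibliography}{99}

\bibitem{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987).

\bibitem{BF} M. Bj\"orklund and A. Fish, \emph{Equidistribution of dilations of polynomial curves in nilmanifolds}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\bibitem{B} J. Bourgain, \emph{A Szemer\'edi type theorem for sets of positive density in $\R^k$}, Israel J. Math. \textbf{54} (1986).

\bibitem{CMP} B. Cook, \'A. Magyar, and M. Pramanik, \emph{A Roth-type theorem for dense subsets of $\R^d$}, Bull. Lond. Math. Soc. \textbf{49} (2017).

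\bibitem{DK} P. Durcik and V. Kova\v{c}, \emph{A Szemer\'edi-type theorem for subsets of the unit cube}, Anal. PDE \textbf{15} (2022), 507--549. Numbering as in arXiv:2003.01189.

\bibitem{DKR} P. Durcik, V. Kova\v{c}, and L. Rimani\'c, \emph{On side lengths of corners in positive density subsets of the Euclidean space}, Int. Math. Res. Not. (2018).

\bibitem{FM} K. J. Falconer and J. M. Marstrand, \emph{Plane sets with positive density at infinity contain all large distances}, Bull. Lond. Math. Soc. \textbf{18} (1986).

\bibitem{F} N. Frantzikinakis, \emph{Multiple correlation sequences and nilsequences}, Invent. Math. \textbf{202} (2015).

\bibitem{FK} N. Frantzikinakis and B. Kuca, \emph{Joint ergodicity for commuting transformations and applications to multiple recurrence}, Invent. Math. \textbf{239} (2025).

\bibitem{FKW} H. Furstenberg, Y. Katznelson, and B. Weiss, \emph{Ergodic theory and configurations in sets of positive density}, in: Mathematics of Ramsey Theory, Springer, 1990.

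\bibitem{GTnil} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012).

\bibitem{GT4} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, III: a polylogarithmic bound for $r_4(N)$}, Mathematika \textbf{63} (2017).

\bibitem{GTZ} B. Green, T. Tao, and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. \textbf{176} (2012); arXiv:1009.3998.

\bibitem{HK} B. Host and B. Kra, \emph{Nilpotent Structures in Ergodic Theory}, Amer. Math. Soc., 2018.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE FOCS, 2023.

\bibitem{KS} V. Kova\v{c} and A. A. Santos Sep\v{c}i\'c, \emph{Near-optimal density theorems for large dilates of large point configurations}, arXiv:2604.18544.

\bibitem{KSS} B. Kra, N. Shah, and W. Sun, \emph{Equidistribution of dilated curves on nilmanifolds}, J. Lond. Math. Soc. \textbf{98} (2018).

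\bibitem{KKL} N. Kravitz, B. Kuca, and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{L98} A. Leibman, \emph{Multiple recurrence theorem for measure preserving actions of a nilpotent group}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem{L05} A. Leibman, \emph{Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold}, Ergodic Theory Dynam. Systems \textbf{25} (2005).

\bibitem{LSS} J. Leng, A. Sah, and M. Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.

\bibitem{Li} W. Littman, \emph{$L^p$--$L^q$-estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. \textbf{23}, Amer. Math. Soc., 1973.

\bibitem{LM} N. Lyall and \'A. Magyar, \emph{Weak hypergraph regularity and applications to geometric Ramsey theory}, arXiv:2301.11319.

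\bibitem{OAI} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024).

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. \textbf{27} (1975).

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper No. 13.

\bibitem{Z} T. Ziegler, \emph{Nilfactors of $\R^m$-actions and configurations in sets of positive upper density in $\R^m$}, J. Anal. Math. \textbf{99} (2006).

\end{thebibliography}

\end{document}
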